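# Beyond Rankin's exponent for corners and Exactly-N, and optimal explicit separations for number-on-forehead communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic number-on-forehead protocol for $k$-player Exactly-$N$ of cost $O_k((\log N)^{1/(k-1)})$. The previous exponent, $1/\lceil\log_2 k\rceil$, came from Rankin's 1961 construction, and ours is smaller for every $k\ge4$. It follows that $[N]^d$ has corner-free subsets of density $\exp(-O_d((\log N)^{1/d}))$. The lower bounds for the simplex removal lemma and the density Hales–Jewett theorem improve in the same way. With $24\log\log N$ players, we show that $O((\log\log N)^2)$ bits suffice.

Exactly-$N$ has been studied largely as a candidate for separating randomized from deterministic protocols. Using a different function, we obtain the optimal explicit separation for every fixed $k$: randomized cost $O(1)$ against nondeterministic cost $\Omega(n)$.

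## 1. Introduction

In the number-on-forehead (NOF) model, $k$ players compute $f(x_1,\dots,x_k)$ by writing bits on a shared blackboard. Player $i$ sees every input except $x_i$. Logarithms are to base 2, and $[N]=\{1,\dots,N\}$.

### 1.1 Exactly-N and corners

Let $D_k(N)$ be the deterministic cost of deciding whether $x_1+\dots+x_k=N$, where $x_i\in[N]$. A *corner* in $\mathbb Z^d$ is a set $\{x,x+\delta e_1,\dots,x+\delta e_d\}$ with $\delta\ne0$. Chandra, Furst and Lipton [CFL] introduced the model and the problem. They showed that the problem is essentially equivalent to finding large corner-free sets in dimension $k-1$.

**Previous bounds.** The progression-free sets of Behrend [Beh] and Rankin [Ran] give, for fixed $k$,
$$D_k(N)\le (1+o(1))\,t\,2^{(t-1)/2}(\log N)^{1/t},\qquad t=\lceil\log k\rceil. \tag{1}$$
The leading constant was improved for $k=3$ by Linial and Shraibman [LS] and Green [Gre]. Hambardzumyan, Pitassi, Sherif, Shirley and Shraibman [HPSSS] improved it for $k>3$. To my knowledge, the exponent $1/t$ has not been improved for any $k$.

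In the other direction, Jaber, Liu, Lovett, Ostuni and Sawhney [JLLOS] proved $D_3(N)\ge(\log N)^{\Omega(1)}$ and $D_4(N)=\Omega(\log\log\log\log N)$.

**Theorem 1.** *For all $k\ge2$ and $N\ge2$,*
$$D_k(N)\le 14^k\,k!\,(1+\log N)^{1/(k-1)}.$$

| Players $k$ | 3 | 4 | 5 | 8 | 16 |
|---|---|---|---|---|---|
| Previous exponent | 1/2 | 1/2 | 1/3 | 1/3 | 1/4 |
| New exponent | 1/2 | 1/3 | 1/4 | 1/7 | 1/15 |

The protocol is fully explicit. It solves Open Problem 3 of [HPSSS], which asks for an advantage over Rankin's construction that grows with $k$. For $k\ge4$ it also solves their Open Problem 1, which asks for an explicit protocol as good as theirs.

**Corollary 2.** *Fix $d\ge2$ and put $k=d+1$. There are constants $c,C>0$ such that the following hold.*

1. *For $N\ge2$, the grid $[N]^d$ can be coloured with at most $2^{C(\log N)^{1/d}}$ colours with no monochromatic corner. In particular, it has a corner-free subset of density at least $2^{-C(\log N)^{1/d}}$.*
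2. *For $n\ge2$, the cube $[k]^n$ can be coloured with at most $2^{C(\log n)^{1/(k-1)}}$ colours with no monochromatic combinatorial line. In particular, it has a line-free subset of density at least $2^{-C(\log n)^{1/(k-1)}}$.*
3. *For every small $\varepsilon>0$ there are $d$-uniform hypergraphs on $v$ vertices, with $v$ arbitrarily large, that contain at most $2^{-c(\log(1/\varepsilon))^d}v^{d+1}$ copies of $K^{(d)}_{d+1}$, yet require $\varepsilon v^d$ edge deletions to destroy all copies.*

The previous bounds, derived from Rankin's sets, have $\lceil\log k\rceil$ in place of $d=k-1$ in the exponents of the logarithms. See Polymath [Pol] for part 2.

However many players there are, the main term of (1) is at least $2^{\Omega(\sqrt{\log\log N})}$. A second protocol does much better.

**Theorem 3.** *If $N$ is large and $k\ge24\log\log N$, then $D_k(N)=O((\log\log N)^2)$, with an absolute implied constant.*

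Thus on $n$-bit inputs, $24\log n$ players need only $O(\log^2 n)$ bits. So Exactly-$N$ cannot supply the lower bounds for polylogarithmically many players that are sought for applications to ACC circuits.

### 1.2 Randomized versus deterministic protocols

Exactly-$N$ has a public-coin protocol of constant cost. A main motivation for studying it, emphasized in [HPSSS], is to find an explicit function that is easy with randomness and hard without it, especially for $k>3$.

**Previous bounds.** For total functions with $n$ bits per player and constant randomized cost, the following lower bounds were known.

- Beame, David, Pitassi and Woelfel [BDPW] obtained $\Omega(n)$ for a non-explicit function and $\Omega(\log n)$ for an explicit one.
- For $k=3$, Kelley, Lovett and Meka [KLM] obtained $\Omega(n^{1/3})$ for an explicit function. Kelley and Lyu [KL] improved this to $\Omega(n^{1/2})$.
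- Yang and Zhang [YZ] obtained $\Omega(n/2^k)$ for an explicit function, but only against one-way protocols.

For $k\ge4$ and unrestricted protocols, I know of no earlier explicit bound beyond $\Omega(\log n)$.

**Theorem 4.** *For every $k\ge2$ and $n\ge k^3 2^{k+9}$ there is a total, polynomial-time computable function $f:(\{0,1\}^n)^k\to\{0,1\}$ such that:*

1. *$f$ has a public-coin NOF protocol of cost $O(k2^k\log k)$ that always accepts 1-inputs and accepts each 0-input with probability at most $1/3$;*
2. *the nondeterministic, and hence the deterministic, NOF complexity of $f$ is at least $n/(k2^{k+7})$.*

For fixed $k$ the gap is $O(1)$ against $\Omega(n)$. This is optimal up to constants, since $n+1$ bits always suffice. For every $k=o(\log n)$ the gap is $n^{o(1)}$ against $n^{1-o(1)}$.

The three theorems have independent proofs.

## 2. Preliminaries

A *cylinder intersection* in $X_1\times\dots\times X_k$ is a set whose indicator is $\prod_i g_i$, where $g_i$ is $\{0,1\}$-valued and does not depend on $x_i$.

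A deterministic protocol of cost $c$ has at most $2^c$ transcripts, and the transcript determines the output. The inputs with a given transcript form a cylinder intersection: $g_i$ records whether player $i$ would write the bits attributed to them. This implies the following standard fact.

> **Star property.** Suppose that $y^{(i)}$ agrees with $y$ outside coordinate $i$, for each $i\in[k]$. If $y^{(1)},\dots,y^{(k)}$ have the same transcript, then $y$ has that transcript too.

The *nondeterministic complexity* of $f$ is the logarithm of the least number of cylinder intersections whose union is $f^{-1}(1)$. It is at most the deterministic complexity.

## 3. Proof of Theorem 1

### 3.1 The idea

As in [LPS] and [HPSSS], announcing the carries turns the integer equation into a vector equation $s=w_1+\dots+w_k=0$. Behrend's idea is to replace this by $\|s\|^2=0$, which involves much smaller numbers. Rankin iterates this step. Each iteration doubles the degree of the equation, so only about $\log k$ iterations are possible.

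We use instead the identity
$$\|s\|^2=\sum_{i=1}^k\langle s,w_i\rangle \tag{2}$$
and test each summand separately. The $k-1$ players other than $i$ all know $w_i$. For them, $\langle s,w_i\rangle=0$ is a *linear* equation of the original kind. Each iteration therefore uses up only one player.

### 3.2 The recursion

Let $Z_k(b)$ be the deterministic NOF cost of deciding whether $y_1+\dots+y_k=0$, for integers with $|y_i|<2^b$.

**Lemma 5.** *For all integers $k\ge3$ and $b,m\ge1$,*
$$Z_k(b)\le 1+\lceil m\log(2k)\rceil+k\,Z_{k-1}(b'),\qquad b'=2\lceil b/m\rceil+\lceil\log(4k^2m)\rceil .$$

*Proof.* Put $q=2^{\lceil b/m\rceil}$, so that $q^m\ge2^b$. Define the linear map
$$\pi:\mathbb Z^m\to\mathbb Z,\qquad \pi(u)=\sum_{a=0}^{m-1}u_aq^a.$$
For $|y|<2^b$, let $v(y)\in\mathbb Z^m$ be the vector of base-$q$ digits of $|y|$, multiplied by the sign of $y$. Then $\pi(v(y))=y$ and $\|v(y)\|_\infty<q$.

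Let
$$K=\{u\in\mathbb Z^m:\ \pi(u)=0,\ \|u\|_\infty<kq\}.$$
For $u\in K$, the entries $u_0,\dots,u_{a-1}$ determine $u_a$ modulo $q$. This leaves at most $2k$ choices for $u_a$. Hence $|K|\le(2k)^m$.

*Step 1: pass to vectors.* Player $k$ computes $y^*=-(y_1+\dots+y_{k-1})$ and uses one bit to say whether $|y^*|<2^b$. If not, the players reject, which is correct. Otherwise player $k$ announces
$$u=v(y_1)+\dots+v(y_{k-1})+v(y^*)\in K,$$
using $\lceil m\log(2k)\rceil$ bits. Define
$$w_i=v(y_i)\quad(i<k),\qquad w_k=v(y_k)-u,\qquad s=w_1+\dots+w_k .$$
Every player other than $i$ knows $w_i$. Also $s=v(y_k)-v(y^*)$, and $v$ is injective. Therefore $\sum_i y_i=0$ if and only if $s=0$. By (2),
$$\sum_i y_i=0\iff \langle s,w_i\rangle=0\ \text{ for every } i\in[k]. \tag{3}$$

*Step 2: test each equation in (3).* Fix $i$, and let $i'$ be the least index different from $i$. Set
$$z_{i'}=\langle w_{i'}+w_i,\,w_i\rangle,\qquad z_j=\langle w_j,w_i\rangle\quad(j\ne i,i').$$
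Then $\sum_{j\ne i}z_j=\langle s,w_i\rangle$.

Every vector in these inner products has sup norm less than $(k+2)q\le2kq$. Hence $|z_j|<4k^2q^2m\le2^{b'}$.

The number $z_j$ depends only on $w_i$ and $w_j$, so every player outside $\{i,j\}$ knows it. The $k-1$ players other than $i$ can therefore run the protocol for $Z_{k-1}(b')$, with $z_j$ on the forehead of player $j$. This decides whether $\langle s,w_i\rangle=0$.

The players do this for $i=1,\dots,k$ and accept if all $k$ tests accept. By (3), the answer is correct. ∎

*Proof of Theorem 1.* Put $C_k=14^kk!$. We prove by induction on $k$ that
$$Z_k(b)\le C_k\,b^{1/(k-1)}\qquad\text{for all } b\ge1. \tag{4}$$

For $k=2$, player 2 announces $y_1$ and player 1 announces the answer. So $Z_2(b)\le b+2\le C_2b$.

For $k\ge3$, put $L=b^{1/(k-1)}\ge1$ and apply Lemma 5 with $m=\lceil L\rceil\le2L$. Since $\log L\le L\le L^{k-2}$,
$$b'\le(2L^{k-2}+2)+(4+2\log k+\log L)\le(9+2\log k)L^{k-2}\le(13L)^{k-2}.$$
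By induction, $Z_{k-1}(b')\le13C_{k-1}L$. Thus
$$Z_k(b)\le2+2L\log(2k)+13kC_{k-1}L\le14kC_{k-1}L=C_kL.$$
This proves (4). For Exactly-$N$, apply (4) to $(x_1,\dots,x_{k-1},x_k-N)$ with $b=\lfloor\log N\rfloor+1$. ∎

## 4. Proof of Corollary 2

Colour each zero-sum vector $y\in\mathbb Z^k$ with $\|y\|_\infty<2^b$ by its transcript in the protocol for (4). This uses at most $2^{C_kb^{1/d}}$ colours. The colouring has the following property.

> $(*)$ If $y+\delta e_1,\dots,y+\delta e_k$ are zero-sum vectors of the same colour, then $\delta=0$.

Indeed, each coordinate of $y$ is a coordinate of one of these vectors, so $y$ is a legal input. By the star property it is accepted. Its sum is $-\delta$, so $\delta=0$.

**Part 1.** Take $b=\lfloor\log(dN)\rfloor+1$. Give $x\in[N]^d$ the colour of $\tilde x=(x,-\sum_i x_i)$. A corner $\{x,x+\delta e_1,\dots,x+\delta e_d\}$ lifts to the vectors $y+\delta e_i$, $i\in[k]$, where $y=\tilde x-\delta e_k$. By $(*)$ it is not monochromatic. The largest colour class gives the density statement.

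**Part 2.** Take $b=\lfloor\log n\rfloor+1$. Give a word with letter counts $a_1,\dots,a_k$ the colour of $(a_1,\dots,a_{k-1},a_k-n)$. A combinatorial line with $\delta\ge1$ wildcard positions gives vectors of the form $y+\delta e_i$, $i\in[k]$. By $(*)$ it is not monochromatic.

**Part 3.** Let $N=\lceil2^{c(\log(1/\varepsilon))^d}\rceil$. If $c$ and $\varepsilon$ are small, the largest colour class $A$ from part 1 has $|A|\ge\sqrt\varepsilon N^d$.

Form a $k$-partite $d$-uniform hypergraph whose parts are $d$ copies of $[N]$ and one copy of $\{-dN,\dots,-1\}$. It has $v=2dN$ vertices. Its edges are the $d$-element subtuples of the tuples $\tilde x$, for $x\in A$.

Any $d$ coordinates of a zero-sum vector determine the remaining one. So the tuples $\tilde x$ give $|A|$ edge-disjoint copies of $K^{(d)}_{d+1}$. For small $\varepsilon$ we have $|A|\ge\varepsilon v^d$, so at least $\varepsilon v^d$ deletions are needed.

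Conversely, any copy has one vertex in each part, because any two of its vertices lie in a common edge. View it as a vector $y$, with sum $-\delta$. Its edge omitting part $i$ comes from the tuple $y+\delta e_i$, which must equal $\tilde x$ for some $x\in A$. By $(*)$, $\delta=0$. Hence there are exactly $|A|\le v^{d+1}/N$ copies.

To make $v$ arbitrarily large, blow up each vertex into a copy of $\mathbb Z/T\mathbb Z$. This multiplies the number of simplices by $T^{d+1}$. Above each old simplex, those whose labels sum to zero form $T^d$ edge-disjoint simplices. Both estimates are therefore preserved. ∎

## 5. Proof of Theorem 3

With many players, the carries need not be announced. After a suitable shift they lie in a short range, and a nonnegative polynomial of degree less than $k$ vanishes on that range. As Håstad and Goldmann [HG] observed, each monomial of such a polynomial is visible to some player. Related savings for other functions appear in [Gro] and [ACFN].

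**Fixing the number of players.** For $k\ge3$ we have $D_k(N)\le D_{k-1}(N)$: replace the last two inputs by the single input $\min(x_{k-1}+x_k,N)$. So we may assume that $k=4R+3$ is the largest integer of this form not exceeding $24\log\log N$.

Put $y_i=x_i$ for $i<k$, and $y_k=x_k-N$. Let $s=\sum_i y_i$ and $J=\lceil\log(kN)\rceil$, so that $|s|<2^J$.

**Choosing a shift.** Given $u_1,\dots,u_{k-1}\in\{0,\dots,7\}$, put $u_k=-\sum_{i<k}u_i$. For $i\in[k]$ and $j\in[J]$, define $\rho_{ij}\in[-\frac12,\frac12)$ by
$$\rho_{ij}\equiv \frac{y_i}{2^j}+\frac{u_i}8\pmod1 .$$
Then $S_j=\sum_{i=1}^k\rho_{ij}$ satisfies $S_j\equiv s/2^j\pmod 1$.

Call $u$ *good* if $\left|\sum_{i<k}\rho_{ij}\right|\le R$ for every $j\in[J]$. We claim that a good $u$ exists.

Choose $u_1,\dots,u_{k-1}$ independently and uniformly. For fixed $j$, the variables $\rho_{ij}$ with $i<k$ are independent. Each is uniform on eight points of $[-\frac12,\frac12)$ with spacing $1/8$, so its mean has absolute value at most $1/16$. For large $N$ we have $R\ge3k/16$. By Hoeffding's inequality and a union bound, $u$ fails to be good with probability at most
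$$2J\exp\left(-\frac{2(k/8)^2}{k}\right)=2Je^{-k/32}=O\left((\log N)^{1-3/(4\ln2)}\right)=o(1).$$
This proves the claim.

Player $k$ can check goodness, and announces the first good $u$ using $3(k-1)$ bits. Now every player other than $i$ knows all the numbers $\rho_{ij}$.

**A gap.** Define
$$F(S)=\prod_{a=-R}^R(S-a)^2,\qquad \Phi=\sum_{j=1}^JF(S_j),\qquad\gamma=(R!/2^R)^4 .$$

If $s=0$, each $S_j$ is an integer of absolute value at most $R+\frac12$. Hence $\Phi=0$.

If $s\ne0$, then $s$ is an odd multiple of $2^{j-1}$ for some $j\in[J]$. For this $j$ we have $S_j\in\mathbb Z+\frac12$. Each of the values $\frac12,\frac32,\dots$ occurs at most twice among the distances $|S_j-a|$. Therefore
$$F(S_j)\ge\prod_{a=1}^R\left(a-\tfrac12\right)^4\ge\gamma.$$
Since $F\ge0$ everywhere, $\Phi\ge\gamma$.

**Estimating $\Phi$.** The polynomial $F(z_1+\dots+z_k)$ has degree $4R+2=k-1$, so each of its monomials omits a variable. Assigning each monomial to the first variable it omits gives
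$$F(z_1+\dots+z_k)=\sum_{i=1}^k G_i(z),$$
where $G_i$ does not involve $z_i$. Player $i$ can compute $\Phi_i=\sum_jG_i(\rho_{1j},\dots,\rho_{kj})$, and $\Phi=\sum_i\Phi_i$.

Summing the absolute values of all monomials gives $|\Phi_i|\le J(k/2+R)^{4R+2}\le Jk^{4R+2}$. Using $R!\ge(R/e)^R$ and $k\le7R$, we get
$$|\Phi_i|/\gamma\le Jk^2(14e)^{4R}=2^{O(k)}.$$
So player $i$ can announce $\Phi_i$ to within $\gamma/(4k)$ using $O(k)$ bits.

The announced values determine $\Phi$ to within $\gamma/4$, which decides whether $s=0$. The total cost is $O(k^2)=O((\log\log N)^2)$. ∎

## 6. Proof of Theorem 4

Our function tests whether a generalized inner product of low-degree functions on a curve vanishes identically. Evaluation at a random point gives the randomized protocol. For the lower bound, we show that the 1-inputs are far denser than any cylinder intersection contained in them.

This is a multiparty, function-field relative of the two-party integer inner product of Chattopadhyay, Lovett and Vinyals [CLV]. Goh and Hatami [GH] used number fields to obtain constant randomized cost in the two-party setting. Curves with many rational points play the corresponding role here.

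### 6.1 The general construction

We use the standard inequality behind the method of Babai, Nisan and Szegedy [BNS]. All averages are uniform over finite sets.

**Lemma 6.** *Let $\phi,g_1,\dots,g_k:X_1\times\dots\times X_k\to[-1,1]$, where $g_i$ does not depend on $x_i$. Then*
$$\Big|\mathbb E_x\,\phi(x)\prod_ig_i(x)\Big|^{2^k}\le\mathbb E_{x^0,x^1}\prod_{\omega\in\{0,1\}^k}\phi(x_1^{\omega_1},\dots,x_k^{\omega_k}).$$

*Proof.* The case $k=1$ is immediate. For $k>1$, Cauchy–Schwarz in $(x_1,\dots,x_{k-1})$ removes $g_k$ and gives
$$\Big|\mathbb E\,\phi\prod_ig_i\Big|^2\le\mathbb E_{x_k^0,x_k^1}\ \mathbb E_{x_1,\dots,x_{k-1}}\ \phi'\prod_{i<k}g_i',$$
where $\psi'$ denotes $\psi(\cdot,x_k^0)\psi(\cdot,x_k^1)$. Raise both sides to the power $2^{k-1}$. Then apply Jensen's inequality and the induction hypothesis. ∎

Let $q\ge k$ be a power of 2 and let $b\ge1$ be an integer. Suppose we have a commutative $\mathbb F_q$-algebra $A$ that is an integral domain, subspaces $V,W\subseteq A$, and a finite nonempty family $\mathcal E$ of $\mathbb F_q$-algebra homomorphisms $A\to\mathbb F_q$. Assume:

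- **(a)** $\dim V=b+1$ and $\dim W\le2kb+1$.
- **(b)** Every product of $k$ elements of $V$ lies in $W$.
- **(c)** Each nonzero element of $W$ is sent to zero by at most one third of the maps in $\mathcal E$.

Put $t=4k2^k$. The $i$th input is $x_i=(x_{i1},\dots,x_{it})\in V^t$, which has $n_0=t(b+1)\log q$ bits. Define
$$P(x)=\sum_{j=1}^t\prod_{i=1}^kx_{ij}\in W,\qquad f(x)=1\iff P(x)=0 .$$

**Proposition 7.** *The function $f$ has a public-coin protocol of cost $t\log q+1$ with the error guarantee of Theorem 4. Its nondeterministic complexity is at least $n_0/2^{k+3}$.*

*Proof. Upper bound.* The public coins select a uniform $e\in\mathcal E$. Player 2 announces $e(x_{11}),\dots,e(x_{1t})$. Player 1 computes
$$e(P(x))=\sum_j\prod_ie(x_{ij})$$
and announces whether it is zero. Property (c) gives the error bound.

*Lower bound.* Let $\chi$ range over the $|W|$ additive characters of $W$. They take values $\pm1$, since the characteristic is 2. Put
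$$\beta(\chi)=\mathbb E_{h_1,\dots,h_k\in V}\ \chi(h_1\cdots h_k).$$
For fixed $h_1,\dots,h_{k-1}$, the function being averaged is a character of $V$ in the variable $h_k$, so its mean is 0 or 1. Hence $\beta(\chi)\ge0$.

The $t$ summands of $P$ are independent, so $\mathbb E_x\chi(P(x))=\beta(\chi)^t$. By orthogonality, keeping only the trivial character,
$$\Pr_x[P(x)=0]=\mathbb E_\chi\,\beta(\chi)^t\ge\frac1{|W|}\ge q^{-2kb-1}. \tag{5}$$

Since $A$ is an integral domain,
$$\mathbb E_\chi\,\beta(\chi)=\Pr[h_1\cdots h_k=0]\le \frac{k}{|V|}\le q^{-b}.$$
Fix a character $\chi$ with $\beta(\chi)\le q^{-b}$.

Let $C\subseteq f^{-1}(1)$ be a cylinder intersection of density $\alpha$. Since $\chi(P(x))=1$ on $C$,
$$\alpha=\mathbb E_x\,\chi(P(x))\,1_C(x).$$
By multilinearity,
$$\sum_{\omega\in\{0,1\}^k} P(x_1^{\omega_1},\dots,x_k^{\omega_k})=P(x^0+x^1),$$
and $x^0+x^1$ is uniformly distributed. Lemma 6 with $\phi=\chi\circ P$ therefore gives $\alpha^{2^k}\le\beta(\chi)^t\le q^{-bt}$. That is,
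$$\alpha\le q^{-4kb}. \tag{6}$$

By (5) and (6), writing $f^{-1}(1)$ as a union of cylinder intersections requires at least $q^{2kb-1}\ge q^{kb}$ of them. Finally,
$$kb\log q\ge\tfrac12k(b+1)\log q=n_0/2^{k+3}.\qquad ∎$$

**An elementary instance.** Take $A=\mathbb F_q[T]$, with $q$ the least power of 2 that is at least $3kb$. Let $V$ and $W$ be the polynomials of degree at most $b$ and at most $kb$. Let $\mathcal E$ consist of the evaluations at points of $\mathbb F_q$. Properties (a)–(c) hold, and we already obtain a gap of $O_k(\log n)$ against $\Omega_k(n)$. To reach constant cost, we need $q$ to be independent of $b$.

### 6.2 Constant field size

We use the following published results. For a rational place $Q$ of a function field, $L(uQ)$ is the space of functions with a pole of order at most $u$ at $Q$ and no other poles.

**Fact 8** (Garcia and Stichtenoth [GS]; Shum et al. [SAKSD]). *Let $\ell\ge8$ be a power of 2 and let $q=\ell^2$. For every $r\ge1$ there is a function field with constant field $\mathbb F_q$ and genus at most $\ell^r$, with a rational place $Q$ and $(\ell-1)\ell^r$ further rational places. For $u<(\ell-1)\ell^r$, a generator matrix of the code obtained by evaluating $L(uQ)$ at these further places can be computed in time polynomial in the length of the code.*

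*Proof of Theorem 4.* Choose a power of 2 with $8k\le\ell<16k$, and put $q=\ell^2$. Given $r\ge1$, put $b=\ell^r$ and take the function field from Fact 8. Let
$$A=\bigcup_{u\ge0}L(uQ),\qquad W=L(2kbQ).$$
Let $\mathcal E$ consist of the evaluations at the $(\ell-1)b$ further places. The ring $A$ is an integral domain because it lies in a field.

The genus is at most $b$, so Riemann's inequality gives $\dim L(2bQ)\ge b+1$. Let $V\subseteq L(2bQ)$ be the subspace corresponding to the first $b+1$ rows of the generator matrix.

Property (a) holds because $\dim L(uQ)\le u+1$. Property (b) holds because pole orders add under multiplication. A nonzero element of $W$ has at most $2kb$ zeros, and $2kb\le(\ell-1)b/3$. This gives (c).

The function $f$ is computable in polynomial time. The generator matrix gives all the values $e(x_{ij})$. By (c), $P(x)=0$ if and only if $e(P(x))=0$ for every $e\in\mathcal E$.

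The input lengths $n_r=t(\ell^r+1)\log q$ satisfy $n_1\le k^32^{k+9}$ and $n_{r+1}\le\ell n_r$. Given $n$, choose the largest $r$ with $n_r\le n$, and pad each input with ignored bits. Then $n_r\ge n/(16k)$. Proposition 7 gives randomized cost $t\log q+1=O(k2^k\log k)$ and nondeterministic complexity at least
$$\frac{n_r}{2^{k+3}}\ge \frac{n}{k2^{k+7}}.\qquad ∎$$

## 7. What remains open

Theorem 1 does not improve Rankin's bound for arithmetic progressions. Lemma 5 needs $k-1$ players to share the vector $w_i$, and in the progression problem the players share no inputs.

The proof of Theorem 4 gives no lower bound for Exactly-$N$ itself, because a character of $x_1+\dots+x_k$ factors into functions of the individual inputs.

I conjecture that Theorem 1 is sharp, so that $D_k(N)=\Theta_k((\log N)^{1/(k-1)})$ for every fixed $k$. For $k=3$ this would imply that Behrend's exponent is optimal.

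## References

- [ACFN] A. Ada, A. Chattopadhyay, O. Fawzi, P. Nguyen. The NOF multiparty communication complexity of composed functions. *Comput. Complexity* 24 (2015).
- [BDPW] P. Beame, M. David, T. Pitassi, P. Woelfel. Separating deterministic from randomized multiparty communication complexity. *Theory Comput.* 6 (2010).
- [Beh] F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. *Proc. Natl. Acad. Sci. USA* 32 (1946).
- [BNS] L. Babai, N. Nisan, M. Szegedy. Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. *J. Comput. System Sci.* 45 (1992).
- [CFL] A. Chandra, M. Furst, R. Lipton. Multi-party protocols. STOC 1983.
- [CLV] A. Chattopadhyay, S. Lovett, M. Vinyals. Equality alone does not simulate randomness. CCC 2019.
- [GH] M. Goh, H. Hatami. Communication complexity of point-line incidences over the reals. arXiv:2606.25192.
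- [Gre] B. Green. Lower bounds for corner-free sets. *New Zealand J. Math.* 51 (2021).
- [Gro] V. Grolmusz. The BNS lower bound for multi-party protocols is nearly optimal. *Inform. and Comput.* 112 (1994).
- [GS] A. Garcia, H. Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. *J. Number Theory* 61 (1996).
- [HG] J. Håstad, M. Goldmann. On the power of small-depth threshold circuits. *Comput. Complexity* 1 (1991).
- [HPSSS] L. Hambardzumyan, T. Pitassi, S. Sherif, M. Shirley, A. Shraibman. An improved protocol for ExactlyN with more than 3 players. ITCS 2024; arXiv:2309.06554.
- [JLLOS] M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni, M. Sawhney. Quasipolynomial bounds for the corners theorem. FOCS 2025; arXiv:2504.07006.
- [KL] Z. Kelley, X. Lyu. More efficient sifting for grid norms, and applications to multiparty communication complexity. Preprint, 2025.
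- [KLM] Z. Kelley, S. Lovett, R. Meka. Explicit separations between randomized and deterministic number-on-forehead communication. STOC 2024.
- [LPS] N. Linial, T. Pitassi, A. Shraibman. On the communication complexity of high-dimensional permutations. ITCS 2019.
- [LS] N. Linial, A. Shraibman. Larger corner-free sets from better NOF Exactly-$N$ protocols. *Discrete Analysis* (2021).
- [Pol] D. H. J. Polymath. Density Hales–Jewett and Moser numbers. In *An Irregular Mind*, Springer, 2010.
- [Ran] R. A. Rankin. Sets of integers containing not more than a given number of terms in arithmetical progression. *Proc. Roy. Soc. Edinburgh Sect. A* 65 (1961).
- [SAKSD] K. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth, V. Deolalikar. A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert–Varshamov bound. *IEEE Trans. Inform. Theory* 47 (2001).
- [YZ] G. Yang, J. Zhang. Deterministic lifting theorems for one-way number-on-forehead communication. ECCC TR25-073.
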